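\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\renewcommand{\AA}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\sa}{{\mathfrak a}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\levi}{{\mathfrak l}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
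\newcommand{\V}{{\mathcal V}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\Lef}{{\mathsf L}}
\newcommand{\Xhat}{\widehat X}
\newcommand{\back}{\backslash}
\newcommand{\disc}{{\mathrm{disc}}}
\newcommand{\cusp}{{\mathrm{cusp}}}
\newcommand{\res}{{\mathrm{res}}}
\newcommand{\conj}[1]{{}^{\sigma}\!#1}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Conjugation of cuspidal representations]{$L^2$-cohomology and the
Galois conjugates of cuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a cohomological cuspidal automorphic representation of a reductive
group $G$ over $\QQ$. We study whether the conjugates of its finite part $\Pi_f$
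under $\Aut(\CC)$ are again cuspidal. We prove that they are when $G$ belongs to
a Shimura datum (with the usual condition on the center) and the automorphism
fixes the reflex field. More precisely, the cuspidal multiplicity space of each
cohomological representation at infinity has an algebraic description, and the
cuspidal part of coherent cohomology is rational whenever the infinitesimal
character is regular. The coefficient system is arbitrary and endoscopy is not
used. For every reductive $G$ we show that $\Aut(\CC)$ permutes the finite parts
of the residual cohomological representations. This answers the question unless
$\Pi_f$ is itself one of them.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sectIntro}
Applying an automorphism $\sigma$ of $\CC$ to the Hecke eigenvalues of a
classical cusp form produces the eigenvalues of another cusp form. Clozel
\cite{Clozel} extended this to $\GL_n$: if $\Pi=\Pi_\infty\otimes\Pi_f$ is
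cuspidal and has cohomology with coefficients in an algebraic representation
$E$, then $\conj\Pi_f$ is the finite part of a cuspidal representation which has
cohomology with coefficients in $\conj E$. Franke \cite{Franke} proved the
corresponding result for the Eisenstein summands of the cohomology of $\GL_n$.
Statements of this kind are needed even to formulate the expected Galois
equivariance of periods and of special values of $L$-functions.

For other groups the question has remained open in general; see
\cite{GanRaghuram} for a discussion and for generic representations of classical
groups. The interior cohomology of a locally symmetric space is rational, and it
lies between the cuspidal cohomology and the image of $L^2$-cohomology. Hence
$\conj\Pi_f$ occurs in the discrete spectrum. If the highest weight of $E$ is
regular, the component at infinity is tempered and Wallach's theorem
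\cite{Wallach} gives cuspidality. For general $E$, and in particular for
constant coefficients, interior cohomology contains residual classes. For
$\GL_n$ these are recognized by their Hecke eigenvalues, but for other groups a
cusp form may share its eigenvalues with an Eisenstein series.

On a Shimura variety one may use coherent cohomology instead. Harris
\cite{HarrisDbar} showed that its interior part is rational, and Blasius,
Harris, and Ramakrishnan \cite{BHR} applied this to Galois conjugation. This
treats holomorphic cusp forms and discrete series with sufficiently regular
parameter. In general the same difficulty reappears, together with a second one:
several representations at infinity contribute to a single coherent cohomology
group, so that $\Pi_\infty$ cannot be followed under conjugation.

In this paper we remove both difficulties. Let $G$ belong to a Shimura datum
with reflex field $F$, and assume that its center has the same split rank over
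$\RR$ as over $\QQ$. For every cohomological representation $\pi$ at infinity
and every $\sigma\in\Aut(\CC/F)$ we construct a $\sigma$-linear isomorphism of
$G(\AA_f)$-modules
\begin{equation*}
\Hom(\pi,\cA_\cusp)\cong\Hom(\conj\pi,\cA_\cusp)
\end{equation*}
(Theorem~\ref{thmMain}). Here $\conj\pi$ is obtained from $\pi$ by an explicit
diagram automorphism. Thus conjugation preserves cuspidality, multiplicity, and
the type at infinity. For an arbitrary reductive group we prove that $\Aut(\CC)$
permutes the finite parts of the residual cohomological representations
(Theorem~\ref{thmResidual}). It follows that all conjugates of $\Pi_f$ are
cuspidal provided $\Pi_f$ is not also the finite part of such a representation.
We do not settle this last case for groups without a Shimura datum, nor in
general for automorphisms which move the reflex field.

Our boundary argument has a parallel in Saper's treatment of $L^2$-cohomology \cite{Saper}. There
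a square-integrable form is studied through its successive restrictions to the
strata $X_P$ of the reductive Borel-Serre compactification. The growth condition
becomes a condition on the weights of $H(\n_P;E)$, and what can survive on a
stratum is decided by comparing the dominant cone with its dual. The resulting
description of $L^2$-cohomology is combinatorial, which makes it suitable for
questions of rationality. We follow the successive restrictions of a single
square-integrable representation. At each step a comparison of cones selects a
stratum on which the restriction is again square-integrable, and we show that
the class of lowest degree survives every step. Cuspidality thereby becomes a
topological condition: a copy of $\pi$ is cuspidal if and only if its class of
lowest degree is interior (Theorem~\ref{thmBoundary}).

The nonvanishing of residual classes in their lowest degree was discovered by
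Rohlfs and Speh \cite{RohlfsSpeh}; in higher degrees they may vanish, as in
\cite{Mundy}. We need the statement for an arbitrary square-integrable
embedding, with no hypothesis on its cuspidal support, and so we give a complete
proof. The use of rational structures on cohomology to conjugate residues of
Eisenstein series is due, for classical groups, to Clozel and Kret
\cite{ClozelKret} and to Clozel, Kret, and Ta\"\i bi \cite{CKT}; the latter use
weighted cohomology for the discrete spectrum, as we do. The remaining
ingredient is an algebraic way of recognizing the lowest class of $\pi$. It is
primitive, it lies in one summand of Faltings's decomposition \cite{Faltings} of
Hodge cohomology, and its Lefschetz dual also lies in one summand. We show that
these conditions characterize it and that the two summands determine $\pi$.

Notation is fixed in \S\ref{sectNotation}. In \S\S\ref{sectLTwo} and
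\ref{sectReps} we recall what is needed about $L^2$-cohomology and cohomological
representations. The local step in the restriction to a stratum is carried out
in \S\ref{sectInduced} and the global argument in \S\ref{sectBoundary}. The
application to arbitrary reductive groups follows in \S\ref{sectResidual}. We
turn to Shimura varieties in \S\ref{sectCoherent}, where Zucker's conjecture is
used to pass from coherent cohomology to cohomology with compact supports. The
lowest class is characterized in \S\ref{sectPrimitive} and the main theorem is
deduced in \S\ref{sectMain}.

\section{Notation}
\label{sectNotation}
\subsection{Algebraic Groups}
Let $G$ be a connected reductive group over $\QQ$ with center $Z$. As in
\cite{Saper}, $A_G$ is the identity component of the real points of the maximal
$\QQ$-split torus of $Z$, and ${}^0G$ is the common kernel of the squares of the
rational characters of $G$. Fix a maximal compact subgroup $K$ of $G(\RR)^0$,
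with Cartan involution $\theta$. Write $\g=\kk\oplus\s$ for the complexified
Cartan decomposition of the Lie algebra of ${}^0G(\RR)$. Fix also a compact
group $K'$ with $K\subseteq K'\subseteq Z(\RR)K$.

For a neat compact open subgroup $K_f\subset G(\AA_f)$ set
\begin{equation*}
S(K_f)=G(\QQ)\back G(\AA)/A_GK'K_f .
\end{equation*}
Its components are locally symmetric spaces $X=\Gamma\back D$. An irreducible
algebraic representation $E$ of $G_\CC$ defines a local system $\EE$. We write
$H(E)$ and $H_c(E)$ for the direct limits over $K_f$ of $H(S(K_f);\EE)$ and
$H_c(S(K_f);\EE)$. The image $H_!(E)$ of $H_c(E)\to H(E)$ is the \emph{interiorcohomology}.

\subsection{Automorphic Forms}
Let $\cA_\disc=\cA_\cusp\oplus\cA_\res$ be the space of automorphic forms which
are square-integrable modulo $A_G$, and on which $A_G$ acts by the inverse of
its character on $E$. Let $\Coh(E)$ be the finite set of irreducible unitary
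$(\g,K')$-modules $\pi$ for which
\begin{equation*}
H(\pi)=H(\g,K';\pi\otimes E)
\end{equation*}
is nonzero. Such a $\pi$ is irreducible over $(\g,K)$, and replacing $K'$ by $K$
does not change $H(\pi)$. For $*\in\{\disc,\cusp,\res\}$ define the
\emph{multiplicity space}
\begin{equation*}
\V_*(\pi)=\Hom_{(\g,K')}(\pi,\cA_*).
\end{equation*}
It is a semisimple admissible $G(\AA_f)$-module. Let $\Pi_*(E)$ be the set of
irreducible $G(\AA_f)$-modules which occur in $\V_*(\pi)$ for some
$\pi\in\Coh(E)$.

\subsection{Conjugation}
For $\sigma\in\Aut(\CC)$ and a complex vector space $V$, put
$\conj V=V\otimes_{\CC,\sigma}\CC$. This applies to $G(\AA_f)$-modules and,
since $G$ is defined over $\QQ$, to $E$. The $G(\QQ)$-equivariant map
$E\to\conj E$ induces $\sigma$-linear $G(\AA_f)$-equivariant bijections
\begin{equation}
\label{eqnBetti}
H(E)\longrightarrow H(\conj E),\qquad H_!(E)\longrightarrow H_!(\conj E).
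\end{equation}

\section{$L^2$-cohomology}
\label{sectLTwo}
\subsection{Harmonic Forms}
\label{ssectHarmonic}
Give $\EE$ an admissible metric and let $\cH(E)$ be the space of $L^2$ harmonic
forms of all levels. By Borel and Garland \cite{BorelGarland},
\begin{equation}
\label{eqnMatsushima}
\cH(E)=\bigoplus_{\pi\in\Coh(E)}\V_\disc(\pi)\otimes H(\pi).
\end{equation}
Let $\overline H(E)$ be the image of $\cH(E)$ in $H(E)$. A smooth closed $L^2$
form has the same class in $H(E)$ as its harmonic projection. Therefore
$\overline H(E)$ is also the image of $L^2$-cohomology, and it contains
$H_!(E)$.

By Borel \cite{Borel}, rapidly decreasing forms compute $H_c(E)$. In particular
cuspidal harmonic forms define interior classes. Integrating against them shows
that a closed automorphic form is not exact if its orthogonal projection to the
cuspidal harmonic forms is nonzero.

\subsection{Rationality}
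The following consequence of the combinatorial description of $L^2$-cohomology
is known.

\begin{prop}
\label{propRational}
The map \eqref{eqnBetti} carries $\overline H(E)$ onto $\overline H(\conj E)$.
\end{prop}

\begin{proof}
Work on one component $X$. Consider the complex of forms which, together with
their differentials, remain $L^2$ after multiplication by any power of the
distance from a basepoint. It consists of $L^2$ forms. It contains the $L^2$
harmonic forms, because the exponents of a square-integrable automorphic form
satisfy strict inequalities. Its cohomology thus has image $\overline H(E)$.

Nair \cite{Nair} identifies this cohomology, compatibly with the map to
$H(X;\EE)$, with a middle weighted cohomology group of the reductive Borel-Serre
compactification $\Xhat$. That group is obtained by truncating the modules
$H(\n_P;E)$ according to their $A_P$-weights. For a representation $E_0$ defined
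over $\QQ$, the group and its map to ordinary cohomology are defined over $\QQ$
\cite{GHM}. (These facts are only needed for semisimple groups, since a finite
cover of $X$ is the product of a torus and a space for the derived group.) Now
realize $E$ as a summand of some $E_0\otimes\CC$.
\end{proof}

\section{Cohomological Representations}
\label{sectReps}
In this section and the next, $\cG$ is either ${}^0G(\RR)^0$ or the
$\theta$-stable Levi subgroup of one of its real parabolic subgroups. The
symbols $\g$, $K$, and $\s$ refer to $\cG$. Induction is normalized so that the
trivial representation is a submodule of $\Ind_P e^{-\rho_P}$.

\subsection{Langlands Parameters}
\label{ssectLanglands}
A \emph{parameter} $\gamma$ consists of three things:
\begin{itemize}
\item a $\theta$-stable Cartan subgroup, with complexified Lie algebra $\h$ and
split component $A$;
\item a discrete series representation $\delta$ of $M'$, where $M'A$ is the
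centralizer of $A$;
\item an element $\Lambda\in\h^*$ which is real on $\sa$ and whose restriction
to $\h\cap\kk$ is a Harish-Chandra parameter of $\delta$.
\end{itemize}
We always assume that $\Lambda$ is \emph{regular integral}, that is,
$\langle\Lambda,\beta^\vee\rangle$ is a nonzero integer for every root $\beta$
of $\h$ in $\g$. Write $\beta>0$ if this integer is positive, and set
\begin{equation}
\label{eqnPsi}
\Psi(\gamma)=\{\,\beta\mid\beta>0,\ \theta\beta<0\,\},\qquad
r(\gamma)=\tfrac12\bigl(\dim\s-\dim A-\#\Psi(\gamma)\bigr).
\end{equation}
Up to an additive constant, $-r(\gamma)$ is Vogan's length function.

For a parabolic subgroup $P'$ with Levi subgroup $M'A$, put
$I(P',\gamma)=\Ind_{P'}(\delta\otimes e^{\Lambda|_\sa})$. Its character does not
depend on $P'$. We use the following facts from
\cite[\S\S6.5, 6.6, 8.1, 8.6]{Vogan}.
\begin{enumerate}
\item[(L1)] If $\Lambda|_\sa$ is weakly antidominant for $P'$, then
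$I(\gamma)=I(P',\gamma)$ has a unique irreducible submodule $J(\gamma)$. Every
irreducible module with real regular integral infinitesimal character is of this
form, and $\gamma$ is unique up to conjugacy.
\item[(L2)] Every composition factor $J(\gamma')$ of $I(\gamma)/J(\gamma)$
satisfies $r(\gamma')>r(\gamma)$.
\end{enumerate}

\subsection{Unitary Representations}
\label{ssectUnitary}
Suppose $J(\gamma)$ is unitary. By Salamanca-Riba \cite{SalamancaRiba}, its
constituents under the identity component are modules $A_\q(\lambda)$, where
$\q=\levi\oplus\uu$ is a $\theta$-stable parabolic subalgebra. Their parameters
are given in \cite[Theorem~6.16]{VZ}. After conjugation, $\h$ is a maximally
split Cartan subalgebra of $\levi$, the roots of $\uu$ are positive, and
\begin{equation}
\label{eqnUnitaryParameter}
\Lambda=\lambda_0+\rho_\levi,\qquad\theta\lambda_0=\lambda_0,\qquad
\langle\lambda_0,\alpha^\vee\rangle=0\ \text{ for all roots $\alpha$ of $\levi$.}
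\end{equation}
Here $\rho_\levi$ is taken for a positive system compatible with an Iwasawa
decomposition of $\levi$. Thus $\Psi(\gamma)$ is the set of roots in the
nilpotent factor of this decomposition, and so
\begin{equation}
\label{eqnLowestDegree}
r(\gamma)=\tfrac12\bigl(\dim\s-\dim(\levi\cap\s)\bigr)=\dim(\uu\cap\s).
\end{equation}

Now let $\cG={}^0G(\RR)^0$. According to \cite[\S5]{VZ}, the members of
$\Coh(E)$ are the modules $\pi=A_\q(\lambda)$ for which $E^*$ contains a
$\q$-stable line $\CC v_\lambda$ whose weight $\lambda$ is fixed by $\theta$.
The module $\pi$ is determined by $\uu\cap\s$ and $\lambda$. It contains the
$K$-type of highest weight $\lambda+2\rho(\uu\cap\s)$ exactly once. With
$r(\pi)=\dim(\uu\cap\s)$, one has
\begin{equation}
\label{eqnVZ}
H^i(\pi)=\Hom_K\bigl(\textstyle\bigwedge^i\s\otimes E^*,\pi\bigr)
\cong\Hom_{\levi\cap\kk}\bigl(\textstyle\bigwedge^{i-r(\pi)}(\levi\cap\s),\CC\bigr).
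\end{equation}
So $H(\pi)$ begins in degree $r(\pi)$, where it is a line. We fix a generator
$\omega_\pi$ of this line and call it the \emph{lowest class}.

\section{Induced Representations}
\label{sectInduced}
Let $Q=\cM N$ be a real parabolic subgroup of $\cG$, with $\theta$-stable Levi
subgroup $\cM$. Let $\tau=J_\cM(\gamma)$ be an irreducible representation of
$\cM$, and assume that $\Lambda$ is regular integral for $\g$. Then $\gamma$ is
also a parameter for $\cG$. We say that $Q$ is \emph{good for $\gamma$} if no
root of $\n$ belongs to $\Psi(\gamma)$. This condition is unaffected by
conjugating $\gamma$ in $\cM$.

\begin{lem}
\label{lemGood}
Suppose $\tau=\tau_0\otimes e^\mu$, where $\tau_0$ is unitary and $e^\mu$ is a
positive character of $\cM$ with $\langle\mu,\beta^\vee\rangle\le0$ for all
roots $\beta$ of $\n$. Then $Q$ is good for $\gamma$.
\end{lem}

\begin{proof}
Apply \eqref{eqnUnitaryParameter} to $\tau_0$. It gives
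$\Lambda=\lambda_0+\rho_\levi+\mu$ with $\levi\subseteq\m$. Each simple root
$\alpha$ of $\levi$ has $\langle\Lambda,\alpha^\vee\rangle=1$. Since $\Lambda$
is regular integral, $\alpha^\vee$ cannot be a sum of two positive coroots of
$\g$. Hence $\levi$ is a standard Levi subalgebra for the positive system
defined by $\Lambda$, and its Weyl group permutes the positive roots outside
$\levi$. The average of $\Lambda$ under this Weyl group is $\lambda_0+\mu$.
Therefore $\langle\lambda_0+\mu,\beta^\vee\rangle>0$ for every positive root
$\beta$ outside $\levi$.

Suppose a root $\beta$ of $\n$ lies in $\Psi(\gamma)$. Then $\beta$ and
$-\theta\beta$ are both positive and both lie outside $\levi$. Since
$\theta\lambda_0=\lambda_0$ and $\theta\mu=-\mu$, we obtain
\begin{equation*}
0<\langle\lambda_0+\mu,\beta^\vee-\theta\beta^\vee\rangle
=2\langle\mu,\beta^\vee\rangle\le0,
\end{equation*}
a contradiction.
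\end{proof}

\begin{lem}
\label{lemInduced}
Suppose $Q$ is good for $\gamma$, and let $E$ be an irreducible
finite-dimensional $\cG$-module.
\begin{enumerate}
\item\label{itemSocle} $J(\gamma)$ is the unique irreducible submodule of
$\Ind_Q\tau$.
\item\label{itemVanish} $H^i(\g,K;\Ind_Q\tau\otimes E)=0$ for $i<r(\gamma)$.
\item\label{itemInject} The map
$H^i(\g,K;J(\gamma)\otimes E)\to H^i(\g,K;\Ind_Q\tau\otimes E)$ is injective for
$i=r(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first count degrees. The involution $\beta\mapsto-\theta\beta$ preserves the
roots of $\n$. Since $Q$ is good, an orbit either is contained in
$-\Psi(\gamma)$ or consists of one positive and one negative root. The number of
positive roots in $\n$ is thus
\begin{equation*}
\ell=\tfrac12\bigl(\dim\n-\#\Psi(\gamma)+\#\Psi_\cM(\gamma)\bigr)
=r(\gamma)-r_\cM(\gamma).
\end{equation*}
By Shapiro's lemma and Kostant's theorem \cite[III, 3.3]{BW}, either
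$\Ind_Q\tau\otimes E$ has no cohomology or
\begin{equation}
\label{eqnShapiro}
H^i(\g,K;\Ind_Q\tau\otimes E)\cong H^{i-\ell}(\m,K\cap\cM;\tau\otimes E')
\end{equation}
for an irreducible summand $E'$ of $H^\ell(\n;E)\otimes e^{\rho_Q}$.

Every $\beta\in\Psi(\gamma)$ satisfies
$\langle\Lambda|_\sa,\beta^\vee\rangle>0$, so the parabolic subgroup in (L1) is
good. A discrete series representation has cohomology only in the middle degree
\cite[II, 5.4]{BW}, which for $\delta$ is $r_{M'A}(\gamma)$. Hence
\eqref{eqnShapiro} shows that $I(\gamma)\otimes E$ has no cohomology below
degree $r(\gamma)$. Using (L2) and descending induction on $r(\gamma)$, we
conclude that
\begin{equation}
\label{eqnStandard}
\begin{gathered}
H^i(\g,K;J(\gamma)\otimes E)=0\quad\text{for $i<r(\gamma)$,}\\
H^{r(\gamma)}(\g,K;J(\gamma)\otimes E)\hookrightarrow
H^{r(\gamma)}(\g,K;I(\gamma)\otimes E).
\end{gathered}
\end{equation}
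Assertion~(\ref{itemVanish}) follows from \eqref{eqnShapiro} and the first line
of \eqref{eqnStandard} applied to $\cM$.

Next we show that $I(P',\gamma)\cong I(\gamma)$ for every good $P'$ with Levi
subgroup $M'A$. These $P'$ correspond to the chambers of $\sa$ in the convex
cone on which all members of $\Psi(\gamma)$ are negative. It is therefore enough
to compare two adjacent chambers in this cone. Let $\cM_1$ be the centralizer of
their common wall. No member of $\Psi(\gamma)$ vanishes on the wall, so
$\Psi_{\cM_1}(\gamma)$ is empty. In particular $\cM_1$ has no real roots, $\h$
is fundamental in $\m_1$, and $r_{\cM_1}(\gamma)$ has the largest possible
value. By (L2), the two representations of $\cM_1$ induced from
$\delta\otimes e^{\Lambda|_\sa}$ are irreducible. They have the same character
and so are isomorphic. Induction in stages gives the claim.

Finally, embed $\tau$ in $I_\cM(P'',\gamma)$ with $P''\subseteq\cM$ as in (L1).
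The parabolic subgroup $P''N$ is good, so
$\Ind_Q\tau\subseteq I(P''N,\gamma)\cong I(\gamma)$. This proves
(\ref{itemSocle}). The second line of \eqref{eqnStandard} then gives
(\ref{itemInject}).
\end{proof}

\section{Restriction to the Boundary}
\label{sectBoundary}
\begin{thm}
\label{thmBoundary}
Let $G$ be a connected reductive group over $\QQ$, let $\pi\in\Coh(E)$, and let
$\phi\in\V_\disc(\pi)$. The class of the harmonic form $\phi\otimes\omega_\pi$
belongs to $H_!(E)$ if and only if $\phi\in\V_\cusp(\pi)$.
\end{thm}

The proof is in \S\ref{ssectProofBoundary}, after a lemma which selects the
stratum to be used.

\subsection{Exponents}
Let $\cG={}^0G(\RR)^0$, let $\Gamma\subset\cG$ be a neat arithmetic subgroup,
and let $\phi$ embed $\pi$ in the automorphic forms on $\Gamma\back\cG$. For a
parabolic $\QQ$-subgroup $P$ write $P(\RR)\cap\cG=N_PM_PA_P$ for the rational
Langlands decomposition. (In the notation of \cite{Saper} this $A_P$ is
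$A_P^G$.) The constant term along $P$ has an expansion
\begin{equation*}
\phi(v)_P(ma)=\sum_\mu a^{\mu+\rho_P}\phi_{P,\mu}(v)(m)
\qquad(v\in\pi,\ m\in M_P,\ a\in A_P).
\end{equation*}
The $\mu$ are real, since $\pi$ has the infinitesimal character of $E^*$. There
are no logarithmic terms: that character is regular, so the center of the
enveloping algebra of $\m_P\oplus\sa_P$ acts semisimply on $\pi/\n_P\pi$.

Let $U_{P,\mu}$ be the image of $\phi_{P,\mu}$. It is a module of automorphic
forms on $M_P$, of finite length. We call $\mu$ an \emph{exponent along $P$} if
$U_{P,\mu}\neq0$. Constant terms are transitive. Thus for $P\subseteq Q$, the
part of the constant term of $U_{Q,\mu}$ along $P$ with exponent $\mu'$ is
$U_{P,\mu+\mu'}$.

For a maximal proper parabolic $\QQ$-subgroup $Q$, let $u_Q$ be the dominant
vector in the line $\sa_Q$ which has length one for the Killing form.
Langlands's criterion \cite[Lemma~5.1]{Langlands}, \cite[I.4.11]{MW}, together
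with transitivity, says that the image of $\phi$ is square-integrable if and
only if $\mu(u_Q)<0$ for all maximal $Q$ and all exponents $\mu$ along $Q$. All
of this, and the next lemma, applies equally to the groups $M_P$ in place of
$\cG$.

\begin{lem}
\label{lemExponent}
Suppose the image of $\phi$ is square-integrable but not cuspidal. Then there
are a maximal $Q$ and an exponent $\mu$ along $Q$ such that $\mu$ is a negative
multiple of $\rho_Q$ and $U_{Q,\mu}$ consists of square-integrable forms.
\end{lem}

\begin{proof}
Up to $\Gamma$-conjugacy there are finitely many pairs $(Q,\mu)$ with $Q$
maximal and $\mu$ an exponent, and there is at least one. Choose one for which
the positive number $t=-\mu(u_Q)$ is least.

Let $P\subset Q$ correspond to a maximal parabolic subgroup of $M_Q$, and let
$\mu'$ be an exponent of $U_{Q,\mu}$ along $P$. Then $\nu=\mu+\mu'$ is an
exponent of $\phi$ along $P$. Let $Q'$ be the other maximal parabolic subgroup
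containing $P$. The restriction of $\nu$ to $\sa_{Q'}$ is an exponent along
$Q'$, so $\nu(u_{Q'})\le-t$. The dominant ray in the orthogonal complement of
$\sa_Q$ in $\sa_P$ is spanned by $u_{Q'}-cu_Q$, where
$c=\langle u_Q,u_{Q'}\rangle<1$. We have
\begin{equation*}
\mu'(u_{Q'}-cu_Q)=\nu(u_{Q'})+ct\le-(1-c)t<0 .
\end{equation*}
Langlands's criterion for $M_Q$ now applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thmBoundary}}
\label{ssectProofBoundary}
Cuspidal classes are interior by \S\ref{ssectHarmonic}. Suppose that $\phi$ is
not cuspidal. Then the same is true of its restriction to some component
$\Gamma\back\cG$, which we again denote by $\phi$. It suffices to find a face of
the Borel-Serre boundary on which the class of $\phi\otimes\omega_\pi$ is
nonzero.

We construct a chain $G=P_0\supset P_1\supset\dots\supset P_k$, exponents
$\mu_i$ along $P_i$, and irreducible square-integrable submodules
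$\tau_i\subseteq U_{P_i,\mu_i}$. Start with $\tau_0=\phi(\pi)$ and $\mu_0=0$. If
$\tau_i$ is not cuspidal, apply Lemma~\ref{lemExponent} to it. This yields
$P_{i+1}$ and a nonzero square-integrable component of the constant term of
$\tau_i$. That component is contained in $U_{P_{i+1},\mu_{i+1}}$, where
\begin{equation}
\label{eqnStep}
\mu_{i+1}=\mu_i-c_i(\rho_{P_{i+1}}-\rho_{P_i}),\qquad c_i>0.
\end{equation}
Being unitary and of finite length, it has an irreducible direct summand
$\tau_{i+1}$. Frobenius reciprocity gives an embedding of
$M_{P_i}A_{P_i}$-modules
\begin{equation}
\label{eqnEmbedding}
\tau_i\otimes e^{\mu_i}\hookrightarrow\Ind(\tau_{i+1}\otimes e^{\mu_{i+1}}).
\end{equation}
The process ends with a cuspidal $\tau_k$, and $k\ge1$. Write
$(P,\mu,\tau)=(P_k,\mu_k,\tau_k)$ and let $\gamma$ be the parameter of
$\tau\otimes e^\mu$. Its $\Lambda$ represents the infinitesimal character of
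$E^*$, so it is regular integral for $\g$.

Suppose $\tau_{i+1}\otimes e^{\mu_{i+1}}$ has parameter $\gamma$. By
\eqref{eqnStep} and Lemma~\ref{lemGood}, no root of $\n_{P_{i+1}}/\n_{P_i}$
belongs to $\Psi(\gamma)$. By \eqref{eqnEmbedding} and
Lemma~\ref{lemInduced}(\ref{itemSocle}), $\tau_i\otimes e^{\mu_i}$ also has
parameter $\gamma$. Descending induction on $i$ shows that $\pi=J(\gamma)$ and
that $P$ is good for $\gamma$. In particular $r(\gamma)=r(\pi)$ by
\eqref{eqnLowestDegree}.

The cohomology of the boundary face attached to $P$ is $H(X_P;\HH(\n_P;E))$. Let
$E_\mu$ be the summand of $H(\n_P;E)$ on which $A_P$ acts by $-\mu-\rho_P$, and
put $K_P=K\cap M_P$. For an $(\m_P,K_P)$-module $U$ there is a natural
isomorphism \cite[III, 3.3]{BW}
\begin{equation}
\label{eqnFace}
H(\g,K;\Ind_P(U\otimes e^\mu)\otimes E)\cong
H(\m_P,K_P;U\otimes E_\mu)\otimes\textstyle\bigwedge\sa_P^*.
\end{equation}
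Restriction to the face is computed by the constant term
\cite[\S1]{Schwermer}. Explicitly, map $\omega_\pi$ by $\phi_{P,\mu}$ into
\eqref{eqnFace} with $U=U_{P,\mu}$, and let $\eta$ be its component in
$\bigwedge^0\sa_P^*$. Then $\eta$ represents the $E_\mu$-component of the
restricted class.

Since $\tau$ consists of cusp forms, there is an orthogonal projection
$U_{P,\mu}\to\tau$, and it is surjective. The resulting map
$\pi\to\Ind_P(\tau\otimes e^\mu)$ is nonzero. By
Lemma~\ref{lemInduced}(\ref{itemInject}) it does not annihilate $\omega_\pi$. By
Lemma~\ref{lemInduced}(\ref{itemVanish}), the space \eqref{eqnFace} for $U=\tau$
vanishes below degree $r(\pi)$, so in degree $r(\pi)$ it involves only
$\bigwedge^0\sa_P^*$. Hence $\eta$ has nonzero image in
$H(\m_P,K_P;\tau\otimes E_\mu)$, which is a space of cuspidal harmonic forms on
$X_P$. By \S\ref{ssectHarmonic}, $\eta$ is not exact. \qed

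\section{Conjugation of Residual Representations}
\label{sectResidual}
\begin{thm}
\label{thmResidual}
Let $G$ be a connected reductive group over $\QQ$ and let $\sigma\in\Aut(\CC)$.
Then $\Pi_f\mapsto\conj\Pi_f$ defines bijections
\begin{equation*}
\Pi_\disc(E)\longrightarrow\Pi_\disc(\conj E),\qquad
\Pi_\res(E)\longrightarrow\Pi_\res(\conj E).
\end{equation*}
\end{thm}

\begin{proof}
By \eqref{eqnMatsushima}, and because cuspidal classes are interior,
$\overline H(E)/H_!(E)$ is a quotient of
$\bigoplus_\pi\V_\res(\pi)\otimes H(\pi)$. By Theorem~\ref{thmBoundary} it
contains a copy of each $\V_\res(\pi)$. Its set of irreducible constituents is
therefore exactly $\Pi_\res(E)$. Since cuspidal harmonic forms inject into
$H(E)$, the set of constituents of $\overline H(E)$ is exactly $\Pi_\disc(E)$.
Now apply \eqref{eqnBetti} and Proposition~\ref{propRational}.
\end{proof}

\begin{cor}
\label{corNotResidual}
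Let $\Pi_f\in\Pi_\cusp(E)\setminus\Pi_\res(E)$. For every $\sigma\in\Aut(\CC)$
we have $\conj\Pi_f\in\Pi_\cusp(\conj E)\setminus\Pi_\res(\conj E)$, and
\eqref{eqnBetti} carries the $\Pi_f$-isotypical part of cuspidal cohomology onto
the $\conj\Pi_f$-isotypical part.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{thmResidual}. The two isotypical
parts then coincide with those of $H_!(E)$ and $H_!(\conj E)$.
\end{proof}

\section{Coherent Cohomology}
\label{sectCoherent}
From now on $G$ belongs to a Shimura datum with reflex field $F$, and
$Z(\RR)/A_G$ is compact. We take $A_GK'$ to be the stabilizer of a point of the
Hermitian symmetric space, so that $S(K_f)$ is the Shimura variety. Write
$\s=\s^+\oplus\s^-$, where $\s^+$ is the holomorphic tangent space, and put
$d=\dim\s^+$.

\subsection{Hodge Types}
\label{ssectTypes}
Fix a Borel subalgebra $\bb_K$ of $\kk$ and a Cartan subalgebra in it; the
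latter is also a Cartan subalgebra of $\g$. Let $\mathcal B$ be the finite set
of Borel subalgebras of $\g$ containing $\bb_K$. One of them is
$\bb_0=\bb_K\oplus\s^-$. For $\bb\in\mathcal B$ let $\lambda_\bb$ be the
$\bb$-highest weight of $E^*$, and set
\begin{equation*}
\kappa_\bb=\lambda_\bb+2\rho(\bb\cap\s^+)=\lambda_\bb+\rho_\bb-\rho_{\bb_0}.
\end{equation*}
These weights are distinct. Let $Z_\bb$ be the dual of the $K'$-module with
highest weight $\kappa_\bb$ occurring in $\bigwedge\s^+\otimes E^*$. By Kostant
\cite{Kostant}, $Z_\bb$ occurs once in the complex
$\bigwedge(\s^+)^*\otimes E$, and $H(\s^+;E)=\bigoplus_\bb Z_\bb$.

An $\EE$-valued form is a section of the homogeneous bundle with fiber
\begin{equation*}
\textstyle\bigwedge(\s^-)^*\otimes\bigl(\bigwedge(\s^+)^*\otimes E\bigr).
\end{equation*}
Let $e_\bb$ act on forms by orthogonal projection onto $Z_\bb$ in the second
factor. Let $\Lef$ be exterior multiplication by the K\"ahler form of the
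Killing metric.

Forms are graded by the weight of the Hodge cocharacter on the second factor.
This grading defines the Hodge filtration $\Fil$. The associated graded of the
exterior derivative is $D''=\bar\partial+\vartheta$, where $\vartheta$ is the
differential of $\bigwedge(\s^+)^*\otimes E$. The Laplacian of the exterior
derivative is twice that of $D''$; it commutes with $\Lef$ and preserves the
grading \cite{ZuckerVHS}. Both $\Lef$ and $e_\bb$ commute with $D''$. Since
$e_\bb$ is self-adjoint, it too commutes with the Laplacian. Thus $\Lef$ and the
$e_\bb$ commute with harmonic projection. On \eqref{eqnMatsushima} they act
through the factors $H(\pi)$.

\subsection{Algebraic Structure}
\label{ssectAlgebraic}
Let $\bN(E)$ be the $D''$-cohomology of the forms which are slowly increasing
together with all derivatives. Let $\bC(E)$ be defined likewise using rapidly
decreasing forms. In both cases we take the limit over $K_f$. We use the
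following known results.
\begin{enumerate}
\item[(C1)] At each level, $\bN(E)$ and $\bC(E)$ are the hypercohomology groups,
on a smooth projective toroidal compactification, of the canonical and
subcanonical extensions of the complex of automorphic vector bundles attached to
$\bigwedge(\s^+)^*\otimes E$. Integration gives a perfect pairing between
$\bN(E)$ and $\bC(E^*)$. See \cite[\S\S2, 3]{HarrisDbar}, \cite{HZI}, \cite{Su}.
\item[(C2)] The filtration $\Fil$ on rapidly decreasing forms induces the Hodge
filtration of the mixed Hodge structure on $H_c(E)$, and its spectral sequence
degenerates. Thus $\bC(E)=\Gr_{\Fil}H_c(E)$. See \cite{Saito},
\cite[\S4]{HZIII}.
\item[(C3)] The functors which send a homogeneous vector bundle on the compact
dual to its canonical and subcanonical extensions are defined over $F$,
compatibly with the action of $G(\AA_f)$. See \cite{HarrisToroidal},
\cite{Milne}, \cite[\S2]{HarrisDbar}.
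\end{enumerate}

Let $\sigma\in\Aut(\CC/F)$. Realize its action on the based root datum of $G$ by
a pinned automorphism $\sigma_*$ of $G_\CC$ preserving $\bb_0$ and our Cartan
subalgebra. By the definition of the reflex field, $\sigma_*$ fixes the Hodge
cocharacter. Hence it preserves $\kk$, $\s^\pm$, and $\bb_K$, and it permutes
$\mathcal B$. Conjugation by $\sigma$ acts through $\sigma_*$ on the highest
weights of irreducible homogeneous bundles.

By (C1) and (C3), $\sigma$ induces $\sigma$-linear $G(\AA_f)$-equivariant
bijections
\begin{equation}
\label{eqnDeRham}
\bC(E)\longrightarrow\bC(\conj E),\qquad\bN(E)\longrightarrow\bN(\conj E).
\end{equation}
They preserve degrees and commute with the natural map $\bC\to\bN$. They carry
$e_\bb$ to $e_{\sigma_*\bb}$, since $e_\bb$ is an isotypical projection of
homogeneous bundles. They commute with $\Lef$ up to a nonzero scalar. Indeed, a
multiple of $\Lef$ is the cup product with the Atiyah class of the canonical
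bundle, and that class comes from a homogeneous extension of $\mathcal O$ by
$\Omega^1$ on the compact dual which is defined over $F$.

\subsection{Comparison with $L^2$-cohomology}
Harmonic projection and inclusion define maps
\begin{equation*}
\bC(E)\xrightarrow{\ a\ }\cH(E)\xrightarrow{\ b\ }\bN(E)
\end{equation*}
which commute with $\Lef$, the $e_\bb$, and $G(\AA_f)$. The Hodge-theoretic
argument in the next proof follows Harris and Zucker \cite[\S5]{HZIII}; see
\cite{Ni} for recent work on these Hodge structures.

\begin{prop}
\label{propComparison}
The composition $ba$ is the natural map, and $b$ is injective on cuspidal
harmonic forms. Every form in the image of $a$ represents a class in $H_!(E)$.
\end{prop}

\begin{proof}
Let $\alpha$ be rapidly decreasing and $D''$-closed. As the metric is complete,
$\alpha-a(\alpha)$ is an $L^2$-limit of forms $D''\beta_i$ with $\beta_i$
compactly supported. It therefore pairs to zero with $\bC(E^*)$, and by (C1) it
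vanishes in $\bN(E)$. A nonzero cuspidal harmonic form pairs nontrivially with
its Hodge dual, which is rapidly decreasing and $D''$-closed. This proves the
first two assertions.

Let $a'\colon H_c^n(E)\to\cH^n(E)$ be harmonic projection. We claim that its
image is a graded subspace for the Hodge grading. To see this, fix the level and
replace $E$ by a representation defined over $\QQ$ which contains it and gives a
pure variation of Hodge structure, say of weight $m$. Zucker's conjecture
\cite{Looijenga}, \cite{SaperStern}, \cite{Saper} identifies $a'$ with the
natural map from $H^n_c$ to the intersection cohomology of the
Baily-Borel-Satake compactification. By \cite{Saito}, $H_c^n$ has weights at
most $n+m$, and this map annihilates the part of smaller weight. So $a'$ factors
through the pure Hodge structure $\Gr^W_{n+m}H_c^n$. The map $a'$ is real, and
by (C2) it respects $\Fil$. It is therefore a morphism of Hodge structures when
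$\cH^n$ is graded by the types of harmonic forms. The claim follows.

Now let $v\in\bC^n(E)$ be homogeneous of Hodge degree $p$. By (C2) it lifts to
$\tilde v\in\Fil^pH_c^n(E)$, and $a(v)$ is the component of degree $p$ of
$a'(\tilde v)$. By the claim, $a(v)$ lies in the image of $a'$. Its class is
therefore interior.
\end{proof}

\section{Primitive Classes}
\label{sectPrimitive}
Let $\pi=A_\q(\lambda)\in\Coh(E)$. After conjugation by $K$ we may assume
$\q\supseteq\bb_K$. Put $k(\pi)=\dim(\levi\cap\s^+)=d-r(\pi)$, and define two
members of $\mathcal B$ by
\begin{equation*}
\bb_\pm(\pi)=\bb_K\oplus(\uu\cap\s)\oplus(\levi\cap\s^\pm).
\end{equation*}
This pair determines $\pi$, since $\uu\cap\s=\bb_-\cap\bb_+\cap\s$ and
$\lambda=\lambda_{\bb_-}$.

\begin{lem}
\label{lemLines}
We have $H(\pi)=\bigoplus_{\bb\subseteq\q}e_\bb H(\pi)$. For each
$\bb\in\mathcal B$ contained in $\q$, the space $e_\bb H(\pi)$ is a line spanned
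by $e_\bb\Lef^j\omega_\pi$, where $j=\dim(\bb\cap\levi\cap\s^+)$.
\end{lem}

\begin{proof}
Let $u^\pm$ span the top exterior power of $\uu\cap\s^\pm$, and put
$u=u^+\wedge u^-$. If $\xi\in\bigwedge(\levi\cap\s)$ is invariant under
$\levi\cap\kk$, then $(u\wedge\xi)\otimes v_\lambda$ is a $\bb_K$-highest weight
vector of weight $\lambda+2\rho(\uu\cap\s)$. Let $Y$ be the space of these
vectors. The corresponding $K$-type occurs once in $\pi$, so evaluation gives a
surjection $H(\pi)\to Y^*$. By \eqref{eqnVZ} the dimensions agree, and it is an
isomorphism.

Kostant's theorem for $\levi$ decomposes $\bigwedge(\levi\cap\s^+)$ into
inequivalent irreducible $\levi\cap\kk$-modules $T_\bb$, indexed by the
$\bb\in\mathcal B$ contained in $\q$. The highest weight line of $T_\bb$ is
$\bigwedge^j(\bb\cap\levi\cap\s^+)$. Hence $Y$ has the basis
\begin{equation*}
y_\bb=\sum_i(u\wedge z_i\wedge\bar z_i)\otimes v_\lambda,
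\end{equation*}
where $z_i$ runs over an orthonormal basis of $T_\bb$.

The space $(u^+\wedge T_\bb)\otimes v_\lambda$ is generated under
$\levi\cap\kk$ by the line
$\bigwedge^{\mathrm{top}}(\bb\cap\s^+)\otimes v_\lambda$. This line is
$\bb_K$-stable of weight $\kappa_\bb$. The space is therefore contained in
$Z_\bb^*$. It follows that the transpose of $e_{\bb'}$ fixes $y_\bb$ if
$\bb'=\bb$ and annihilates it otherwise. This gives the decomposition into
lines.

The transpose of $\Lef$ is contraction $\iota$ with the K\"ahler form. Since
$\uu$ is orthogonal to $\q$ for the Killing form,
$\iota(u\wedge\xi)=u\wedge\iota\xi$ for $\xi\in\bigwedge(\levi\cap\s)$. For
$z\in\bigwedge^j\s^+$ one has $\iota^j(z\wedge\bar z)=c_j|z|^2$, with $c_j\ne0$
independent of $z$. Thus $\iota^jy_\bb$ is a nonzero multiple of
$u\otimes v_\lambda$. Consequently $\Lef^j\omega_\pi$ does not vanish on
$y_\bb$.
\end{proof}

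Let $\mathbf M$ be a graded vector space on which $\Lef$ and the $e_\bb$ act,
for example $\bC(E)$ or $\cH(E)$. With $k=k(\pi)$, define
\begin{equation}
\label{eqnConditions}
\mathbf M[\pi]=\bigl\{\,v\in e_{\bb_-(\pi)}\mathbf M^{d-k}\bigm|
\Lef^kv\in e_{\bb_+(\pi)}\mathbf M,\ \ \Lef^{k+1}v=0\,\bigr\}.
\end{equation}

\begin{prop}
\label{propPrimitive}
For every $\pi\in\Coh(E)$ we have $\cH(E)[\pi]=\V_\disc(\pi)\otimes\omega_\pi$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemLines}, the lowest degree of $H(\pi)$ is $d-k$ and corresponds
to $\bb_-(\pi)$, while the highest is $d+k$ and corresponds to $\bb_+(\pi)$. So
$\omega_\pi\in H(\pi)[\pi]$.

Conversely, by \eqref{eqnMatsushima} it suffices to consider a nonzero
$v\in H(\pi')[\pi]$ with $\pi'\in\Coh(E)$. Since $v$ has degree $d-k$ and
$\Lef^{k+1}v=0$, it is primitive, and hence orthogonal to the image of $\Lef$.
By Lemma~\ref{lemLines}, $v$ is a multiple of
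$e_{\bb_-(\pi)}\Lef^j\omega_{\pi'}$ for some $j$. As $e_{\bb_-(\pi)}$ is an
orthogonal projection, $v$ is not orthogonal to $\Lef^j\omega_{\pi'}$. Therefore
$j=0$. This means that $v\in\CC\omega_{\pi'}$, $\bb_-(\pi')=\bb_-(\pi)$, and
$k(\pi')=k$. Then $\Lef^kv$ is a nonzero class of highest degree in $H(\pi')$,
so $\bb_+(\pi')=\bb_+(\pi)$. It follows that $\pi'=\pi$.
\end{proof}

\section{Conjugation of Cuspidal Representations}
\label{sectMain}
For $\pi=A_\q(\lambda)\in\Coh(E)$ with $\q\supseteq\bb_K$, and for
$\sigma\in\Aut(\CC/F)$, define
\begin{equation*}
\conj\pi=A_{\sigma_*\q}(\sigma_*\lambda)\in\Coh(\conj E).
\end{equation*}
It is characterized by $\bb_\pm(\conj\pi)=\sigma_*\bb_\pm(\pi)$. If $G$ is an
inner form of a split group, then $\conj\pi=\pi$.

\begin{thm}
\label{thmMain}
Let $G$ belong to a Shimura datum with reflex field $F$, and assume that
$Z(\RR)/A_G$ is compact. Let $E$ be any irreducible algebraic representation and
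let $\pi\in\Coh(E)$.
\begin{enumerate}
\item\label{itemFormula} The map $\phi\mapsto b(\phi\otimes\omega_\pi)$ is an
isomorphism of $G(\AA_f)$-modules
\begin{equation*}
\V_\cusp(\pi)\cong\Image\bigl(\bC(E)[\pi]\longrightarrow\bN(E)\bigr).
\end{equation*}
\item\label{itemConjugate} For every $\sigma\in\Aut(\CC/F)$, the maps
\eqref{eqnDeRham} induce a $\sigma$-linear $G(\AA_f)$-equivariant bijection
$\V_\cusp(\pi)\to\V_\cusp(\conj\pi)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $v\in\bC(E)[\pi]$. Then $a(v)\in\cH(E)[\pi]$, so by
Proposition~\ref{propPrimitive} we have $a(v)=\phi\otimes\omega_\pi$ for some
$\phi\in\V_\disc(\pi)$. The class of this form is interior by
Proposition~\ref{propComparison}. Hence $\phi$ is cuspidal by
Theorem~\ref{thmBoundary}.

Conversely, let $\phi$ be cuspidal. The form $\phi\otimes\omega_\pi$ is rapidly
decreasing and $D''$-closed, and it satisfies the conditions in
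\eqref{eqnConditions} pointwise. It thus defines an element of $\bC(E)[\pi]$
whose harmonic projection is $\phi\otimes\omega_\pi$. We have shown that
\begin{equation*}
a\bigl(\bC(E)[\pi]\bigr)=\V_\cusp(\pi)\otimes\omega_\pi .
\end{equation*}
Applying $b$ and Proposition~\ref{propComparison} gives (\ref{itemFormula}).

By \S\ref{ssectAlgebraic}, the maps \eqref{eqnDeRham} carry $\bC(E)[\pi]$ onto
$\bC(\conj E)[\conj\pi]$ and commute with $\bC\to\bN$. So (\ref{itemConjugate})
follows from (\ref{itemFormula}).
\end{proof}

\begin{cor}
\label{corConjugate}
Under the hypotheses of the theorem, let $\Pi_f$ be an irreducible admissible
$G(\AA_f)$-module and let $\sigma\in\Aut(\CC/F)$. Then $\pi\otimes\Pi_f$ and
$\conj\pi\otimes\conj\Pi_f$ have the same multiplicity in the cusp forms. In
particular
\begin{equation*}
\Pi_f\in\Pi_\cusp(E)\quad\Longleftrightarrow\quad
\conj\Pi_f\in\Pi_\cusp(\conj E).
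\end{equation*}
If $F$ is $\QQ$ or an imaginary quadratic field, this equivalence holds for all
$\sigma\in\Aut(\CC)$.
\end{cor}

\begin{proof}
Only the last sentence needs comment. In that case $\Aut(\CC)$ is generated by
$\Aut(\CC/F)$ and complex conjugation, and the complex conjugate of a cusp form
is a cusp form.
\end{proof}

For example, if $G=\mathrm{GSp}_{2g}$, then the cuspidal multiplicity of
$\pi\otimes\conj\Pi_f$ is independent of $\sigma\in\Aut(\CC)$ for every
cohomological $\pi$, tempered or not.

\begin{cor}
\label{corCoherent}
Under the hypotheses of the theorem, let $\mathcal Z$ be an irreducible
automorphic vector bundle with regular infinitesimal character, and let
$\sigma\in\Aut(\CC/F)$. Then $\sigma$ carries the cuspidal subspace of
$H^i(\mathcal Z^{\mathrm{can}})$ onto that of
$H^i(\conj{\mathcal Z}^{\mathrm{can}})$. It carries the contribution of each
$\pi$ onto the contribution of $\conj\pi$.
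\end{cor}

\begin{proof}
The bundle $\mathcal Z$ is attached to $Z_\bb$ for some $E$ and $\bb$. By (C1),
the cohomology of $\mathcal Z^{\mathrm{can}}$ is $e_\bb\bN(E)$, up to a shift of
degree. Its cuspidal subspace is the sum over $\pi$ of the spaces
$b(\V_\cusp(\pi)\otimes e_\bb H(\pi))$. By Lemma~\ref{lemLines}, such a space is
zero unless $\bb\subseteq\q$, in which case it equals
$e_\bb\Lef^j\,b(\V_\cusp(\pi)\otimes\omega_\pi)$. Apply Theorem~\ref{thmMain}.
\end{proof}

\begin{rem*}
Theorem~\ref{thmMain} uses the rational structure \eqref{eqnDeRham}, not
\eqref{eqnBetti}. We make no claim that all of cuspidal cohomology is preserved
by \eqref{eqnBetti}; Corollary~\ref{corNotResidual} proves this only away from
$\Pi_\res(E)$. The projections $e_\bb$, which separate cuspidal classes from
residual ones with the same finite part, refine the Hodge decomposition. They
need not be compatible with the Betti rational structure.
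\end{rem*}

\end{document}
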